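# Confinement and collision of bubbles for global solutions of the energy-critical heat equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the bubbles of a global solution of the energy-critical heat equation can neither escape to infinity nor spread out. This holds for all $\dot H^1$ data when $n\ge7$, and for data in $\dot H^1\cap L^q$, $q<n/2$, when $3\le n\le6$. Nothing is assumed about the sign, the symmetry, or the number and shape of the bubbles. In contrast, we show that for $n\ge7$ any number of bubbles can collide at one point in infinite time.

## 1. Introduction and main results

Let $n\ge3$, $p=\frac{n+2}{n-2}$ and $D=\frac{n-2}2$. We study global solutions of
$$
u_t=\Delta u+|u|^{p-1}u\ \text{ in }\mathbb R^n\times(0,\infty),\qquad u(\cdot,0)=u_0\in\dot H^1(\mathbb R^n),\tag{1.1}
$$
in the class $C([0,\infty);\dot H^1)\cap L^\infty_{\rm loc}((0,\infty);L^\infty)$. The equation is the gradient flow of
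$$
E(u)=\int e(u)\,dx,\qquad e(u)=\tfrac12|\nabla u|^2-\tfrac1{p+1}|u|^{p+1}.
$$
Its positive steady states are the Aubin–Talenti bubbles
$$
W_{\lambda,z}(x)=\lambda^{-D}W\Big(\frac{x-z}\lambda\Big),\qquad W(x)=\alpha_n(1+|x|^2)^{-D},\qquad\alpha_n=[n(n-2)]^{D/2}.
$$
It also has many sign-changing steady states, which are not classified.

In low dimensions, the tail of $u_0$ can drive a bubble for all time. Fila and King [FK] predicted its scale for data decaying like $|x|^{-\gamma}$, and found a threshold at $\gamma=2$. Rigorous examples include the following.

- $n=3,4$: concentrating bubbles, by del Pino–Musso–Wei [dPMW1] and Wei–Zhang–Zhou [WZZ].
- $n=5$, $\frac32<\gamma\le2$: spreading bubbles, by Li–Wei–Zhang–Zhou [LWZZ].
- $n=6$, $u_0\in\dot H^1$: spreading and oscillating bubbles, by Harada [Ha2].
- $n=5$, non-radial data decaying more slowly than $|x|^{-2}$: a bubble whose center and maximum points escape to infinity, by Harada–Zhang [HZ].

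Rigidity is known in more restricted settings. Collot–Merle–Raphaël [CMR] treated solutions near one bubble for $n\ge7$, and Harada [Ha1] did so for $n=6$ with $H^1$ data. Radial solutions were studied by Kim–Merle [KM1] and T. Kim [Ki], and radial towers were built in [dPMW2]. Without symmetry, Aryan [Ar] proved continuous-in-time bubbling for $\dot H^1$-bounded solutions.

Kim and Merle [KM2] classified several non-radial multi-bubble regimes for $n\ge7$. They assume that, along a sequence of times, the scales and centers are bounded and the centers have distinct limits. They also found two formal conservation laws for the parameters, whose error terms were not controlled. These works and the example of [HZ] lead to the following question.

**Question.** *When can the bubbles of a global solution escape to infinity? Can they collide?*

Our first theorem shows that escape requires a slowly decaying initial value in dimension at most six.

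**Theorem 1.1.** *Let $u$ be a global solution of (1.1). If $3\le n\le6$, assume that $u_0\in L^q$ for some $1\le q<n/2$.*

*(i) We have*
$$
\lim_{R\to\infty}\ \sup_{t\ge0}\int_{|x|>R}\big(|\nabla u|^2+|u|^{p+1}\big)dx=0.\tag{1.2}
$$
*For each $m<n-2$ there are $C,R,t_*>0$ and $\beta>1$ such that $|u(x,t)|\le C(|x|^{-m}+t^{-\beta})$ for $|x|\ge R$, $t\ge t_*$.*

*(ii) Either $u(t)\to0$ in $\dot H^1$, or $\liminf_{t\to\infty}\|u(t)\|_\infty>0$ and the maximum points of $|u(\cdot,t)|$ lie in a fixed ball for all large $t$.*

*(iii) If $n\ge5$, then for each $x_0\in\mathbb R^n$ there is $M_\infty(x_0)\in\mathbb R$ such that*
$$
\lim_{R\to\infty}\limsup_{t\to\infty}\Big|\int_{B_R}\big(|x-x_0|^2e(u)-Du^2\big)dx-M_\infty(x_0)\Big|=0.
$$

Thus the boundedness assumed in [KM2] is automatic, and both formally conserved quantities have limits.

**Corollary 1.2.** *Let $u$ be as in Theorem 1.1. Suppose that $t_k\to\infty$ and*
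$$
u(t_k)-\sum_{i=1}^J\iota_iW_{\lambda_{ik},z_{ik}}\to0\ \text{ in }\dot H^1,
$$
*where $\iota_i=\pm1$ and the parameters are asymptotically orthogonal. Then all $\lambda_{ik}$ and $z_{ik}$ are bounded. If $n\ge5$, then*
$$
\sum_iz_{ik}\qquad\text{and}\qquad\sum_i\Big(|z_{ik}|^2+\frac{n+2}{n-4}\lambda_{ik}^2\Big)
$$
*converge to limits that depend only on $u$.*

The other hypothesis of [KM2] can fail. For $N\ge2$, let $e_1,\dots,e_N$ be the vertices of the regular polygon on the unit circle of $\mathbb R^2\times\{0\}$ with $e_1=(1,0,\dots,0)$. Put
$$
S=\sum_{j=2}^N|e_1-e_j|^{2-n},\qquad\kappa=\frac{\alpha_nD\int W^p}{\int(\partial_1W)^2}.
$$

**Theorem 1.3.** *For every $n\ge7$ and $N\ge2$, there is a global solution of (1.1) such that, as $t\to\infty$,*
$$
\Big\|u(t)-W+\sum_{j=1}^NW_{\lambda(t),r(t)e_j}\Big\|_{\dot H^1}\to0,
$$
$$
r(t)=(1+o(1))\Big(\frac{(n-4)\kappa}S\,t\Big)^{-\frac1{n-4}},\qquad\lambda(t)=(1+o(1))\,S^{-1/D}r(t)^2.
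$$

**Remark 1.4.**

1. Theorem 1.1 covers all $H^1$ data when $n\ge5$. For $n\ge7$ the $L^q$ condition is automatic, because $p+1<n/2$.
2. The exponent $n/2$ cannot be raised when $n=5,6$. The solution of [LWZZ] with $\gamma=2$ has data in $L^q(\mathbb R^5)$ for all $q>5/2$. Its scale grows like $(\ln t)^2$, so (1.2) fails. The spreading solution of [Ha2] violates (1.2) with data in $\dot H^1(\mathbb R^6)\subset L^3$. We do not claim sharpness for $n=3,4$.
3. The $N$ bubbles in Theorem 1.3 have the same scale, so they do not form a tower. Their rate $t^{-2/(n-4)}$ differs from the rates $t^{-2/(n-6)}$, $t^{-1/(n-4)}$ and $t^{-1/(n-3)}$ of [KM2]. Finite-time collisions are impossible for $n\ge7$ by Miura–Takahashi–Zhou [MTZ]. For collisions in other critical equations, see [MR, CGMN].

The proof of Theorem 1.1 uses a second moment of the energy. Waldron [Wa] combined such a moment with a concentration radius and neck estimates for the Yang–Mills flow. In [MTZ] this method was adapted to finite-time blow-up for (1.1), and the correction $-Du^2$ comes from that paper. Our new ingredient is a moment *relative to the radiation*. It satisfies an exact identity with no cut-off. Its only source term is bounded by the size of the radiation times a power of the concentration radius.

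For Theorem 1.3, the large bubble makes each small one shrink, while the other small ones make it expand. We hold these two effects in an unstable balance, and the small bubbles then attract each other. The proof uses corrected modulation parameters in the spirit of [CMR, KM1, KM2] and a topological argument as in [CMM].

The paper is arranged as follows. Section 2 shows that global solutions are small at the parabolic scale. Section 3 separates the radiation and derives the moment identity. Section 4 proves Theorem 1.1 and Corollary 1.2. Section 5 derives the reduced equations for colliding bubbles, and Section 6 completes the construction.

### Notations

- $f(u)=|u|^{p-1}u$, $F(u)=|u|^{p+1}/(p+1)$ and $\Lambda=x\cdot\nabla+D$. Note that $D(p+1)=n$ and $D(p-1)=2$.
- $\|\cdot\|_s$ is the $L^s(\mathbb R^n)$ norm, $\langle\cdot,\cdot\rangle$ is the $L^2$ pairing, and $\langle x\rangle=(1+|x|^2)^{1/2}$.
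- $B_r=B(0,r)$ and $Q_r(x,t)=B(x,r)\times(t-r^2,t)$.
- $\chi$ is smooth, $0\le\chi\le1$, $\chi=1$ on $B_1$, and $\chi=0$ outside $B_2$.
- $a\lesssim b$ means $a\le Cb$, and $a\sim b$ means $a\lesssim b\lesssim a$. In Sections 2–4, constants may depend on $u$ but not on time.

## 2. Global solutions at the parabolic scale

We use the standard local and small-data theory [We, BC, CIT]. If $\|v(0)\|_{p+1}$ is small, the solution $v$ is global and $t^{D/2}\|v(t)\|_\infty\le C_n\|v(0)\|_{p+1}$. If $v(0)$ is small in $\dot H^1$, then also $v(t)\to0$ in $\dot H^1$.

**Lemma 2.1.** *Let $u$ be a global solution, and let $t\ge5r^2$.*

*(a) $\int_0^\infty\|u_t\|_2^2\,dt\le E(u_0)$.*

*(b) $r^{-2}\iint_{Q_r(x,t)}(|\nabla u|^2+|u|^{p+1})\le C$.*

*(c) For each $\varepsilon>0$ there is $\varepsilon_1>0$ such that, if the quantity in (b) is at most $\varepsilon_1$, then $r^D|u(x,t)|\le\varepsilon$.*

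*The constants depend on $u$ only through $\|u_0\|_{\dot H^1}$.*

*Proof.* These are known consequences of the Giga–Kohn energy [GK],
$$
\int\Big(e(u)+\frac D{4\tau}u^2\Big)(y,t-\tau)\,e^{-|y-x|^2/4\tau}\,dy,\qquad0<\tau\le t.
$$
It is nonnegative and nondecreasing in $\tau$. By Hölder's inequality at $\tau=t$, it is at most $C_n\|u_0\|_{\dot H^1}^2$. Letting $\tau\to\infty$ with $t-\tau$ fixed gives $E\ge0$ along the flow, and (a) follows.

Statements (b) and (c) are [MTZ, Lemma 2.2 and Proposition 2.4]; see also [CDZ]. The constants in those proofs depend on the solution only through an upper bound for the Giga–Kohn energies. ∎

**Lemma 2.2.** *For every global solution and every $\delta>0$, as $T\to\infty$,*
$$
\frac1T\int_{T/2}^T\int_{|x|\ge\delta\sqrt T}\big(|\nabla u|^2+|u|^{p+1}\big)\to0,\qquad\sup_{|x|\ge\delta\sqrt T}T^{D/2}|u(x,T)|\to0.
$$

*Proof.* Fix $t_1>0$. Put $g=u-u(t_1)$ and $\eta_1^2=\int_{t_1}^\infty\|u_t\|_2^2$. Then $\|g(t)\|_2\le\eta_1\sqrt t$ for $t\ge t_1$. For a Lipschitz function $0\le\psi\le1$, set $A_\psi(t)=\int\psi^2(|\nabla u|^2+|u|^{p+1})$.

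Testing the equation with $\psi^2g$ controls $\int\psi^2(|u|^{p+1}-|\nabla u|^2)$. We combine this with the definition of $e(u)$ and use Young's inequality to get
$$
A_\psi(t)\lesssim\Big(\int\psi^2e(u(t))\Big)_++\|g\|_2\|u_t\|_2+\|g\nabla\psi\|_2^2+A_\psi(t_1).\tag{2.1}
$$
The choice $\psi=1$ gives $\int_{t_1}^T\|\nabla u\|_2^2\,dt\le(C+o(1))T$, with $C$ independent of $t_1$. Indeed, we may apply (2.1) once with $t_1=1$.

Now take $\psi=1-\chi(2x/(\delta\sqrt T))$, so that $A_\psi(t_1)\to0$. The local energy identity is
$$
\frac d{dt}\int\psi^2e(u)=-\int\psi^2u_t^2-2\int\psi u_t\nabla\psi\cdot\nabla u.
$$
It gives $\int\psi^2e(u(t))\le o(1)+C\eta_1/\delta$ on $[t_1,T]$. By (2.1),
$$
\limsup_{T\to\infty}\frac1T\int_{t_1}^TA_\psi\,dt\le C_\delta(\eta_1+\eta_1^2).
$$
Letting $t_1\to\infty$ proves the first claim. The second follows from Lemma 2.1(c). ∎

## 3. Radiation, core and the relative moment

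Let $u$ satisfy the hypotheses of Theorem 1.1. Put $\theta=\min(p,2)$. Fix $a\in(D/\theta,D)$, with $a>1$ if $n\ge5$, and set $m=D+a$. Thus $m$ can be arbitrarily close to $n-2$. Let $\varepsilon>0$ be small, depending on $n,a,q$.

### 3.1. The radiation and the core

Let $\varepsilon'\ll\varepsilon$. By Lemma 2.2 there is a time $t_0$ with two properties:

- $t^{D/2}|u|\le\varepsilon'$ whenever $t\ge t_0$ and $|x|\ge\sqrt t/2$;
- $\|\nabla u(t_0)\|_{L^2}+\|u(t_0)\|_{L^{p+1}}\le\varepsilon'$ on $\{|x|\ge\sqrt{t_0}/2\}$.

After rescaling, $t_0=1$. Let $v$ solve the equation for $t\ge1$ with $v(1)=(1-\chi(2x))u(1)$, and put
$$
w=u-v.
$$
Since $v(1)$ is small in $\dot H^1\cap L^\infty$,
$$
\|v(t)\|_\infty\le\varepsilon t^{-D/2},\qquad\|v(t)\|_{\dot H^1}\to0.\tag{3.1}
$$

We claim that, for some $\beta>1$,
$$
|v|+t^{1/2}|\nabla v|+t|v_t|\lesssim t^{-\beta}\qquad(t\ge2).\tag{3.2}
$$
By parabolic regularity it suffices to bound $v$. For $n\ge7$ we take $\beta=D/2$.

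For $n\le6$, interpolation lets us assume $\frac{2n}{n+2}\le q<\frac n2\le p+1$. Since $f(u)$ is continuous in time with values in $L^{2n/(n+2)}$, Duhamel's formula gives $u(1)\in L^q$. By (3.1), $|v|^{p-1}\le\varepsilon^{p-1}/t$. Hence
$$
|v(t)|\le t^{\varepsilon^{p-1}}e^{(t-1)\Delta}|v(1)|\lesssim t^{\varepsilon^{p-1}-n/(2q)},
$$
which proves the claim.

Set $\sigma=\min(|x|,\sqrt t)$. Define the *core* and its radius by
$$
\mathcal C=\{(x,t):t\ge1,\ \sigma^D|u|\ge\varepsilon\},\qquad\rho(t)=\max\big(\{1\}\cup\{|x|:(x,s)\in\mathcal C,\ s\le t\}\big).
$$
The function $\rho$ is nondecreasing. The choice of $t_0$ and Lemma 2.2 give
$$
\rho(t)\le\sqrt t,\qquad\rho(t)=o(\sqrt t).\tag{3.3}
$$
Our goal is to show that $\rho$ is bounded.

### 3.2. Decay outside the core

**Lemma 3.1.** *For $t\ge1$ and $|x|>\rho(t)$,*
$$
|w(x,t)|\le C(n,a)\,\varepsilon\rho(t)^a|x|^{-m}\langle x/\sqrt t\rangle^{-2n}.\tag{3.4}
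$$
*The same bound holds for $\sigma|\nabla w|$ when $t\ge2$ and $|x|\ge2\rho(t)$.*

*Proof.* Let $h=|x|^{-m}(1+z)^{-n}$, where $z=|x|^2/(At)$ and $A\ge1$. Direct calculation gives a constant $C_0=C_0(n)\ge1$ such that
$$
\frac{h_t-\Delta h}h\ge\frac{m(n-2-m)}{|x|^2}+\frac z{1+z}\Big(\frac nt-\frac{C_0}{|x|^2}\Big).
$$
If $|x|^2\le C_0t$, then $z\le C_0/A$, and for large $A$ the right side is at least half of its first term. If $|x|^2\ge C_0t$, the second term is at least $c/t$. Hence $h_t-\Delta h\ge c\sigma^{-2}h$, with $c=c(n,a)>0$.

We have $w_t=\Delta w+Vw$, where $V=(f(u)-f(v))/w$ is bounded on finite time intervals. Outside $\mathcal C$,
$$
0\le V\le p\varepsilon^{p-1}\sigma^{-2}\le c\sigma^{-2}.
$$
Fix $t$, and consider the complement of $\mathcal C$ in $(\mathbb R^n\setminus\{0\})\times(1,t]$. At a boundary point $(x,s)\in\mathcal C$ we have $|x|\le\min(\rho(t),\sqrt s)$. Therefore
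$$
|w|\le2\varepsilon|x|^{-D}\le2^{n+1}\varepsilon\rho(t)^ah.
$$
The same holds on the initial boundary, since $|w(1)|\le|u(1)|$ and $w(1)$ is supported in $\overline{B_1}$. Also $h\to\infty$ as $x\to0$, and $w\to0$ as $|x|\to\infty$. The maximum principle gives (3.4). Interior estimates on cylinders of radius $\sigma/4$ give the gradient bound. ∎

### 3.3. The moment identity

Define
$$
G=F(v+w)-F(v)-f(v)w,\qquad\Xi=f(v+w)-f(v)-f'(v)w,
$$
$$
M(t)=\int|x|^2\Big(\frac12|\nabla w|^2-G\Big)dx-D\int w^2\,dx.
$$
Since $w(1)$ has compact support, $w,\nabla w,\nabla^2w$ and $w_t$ have Gaussian decay, locally uniformly in $t>1$. This justifies the integrations by parts below.

**Proposition 3.2.** *For $t>1$,*
$$
M'(t)=-\int|x|^2w_t^2+\int\Xi\,\big(2\Lambda v-|x|^2v_t\big).\tag{3.5}
$$
*For $2\le\tau\le t\le2\tau$,*
$$
\int_\tau^t\!\!\int|\Xi|\,\big|2\Lambda v-|x|^2v_t\big|\lesssim\tau^{1-\beta}\rho(t)^D.\tag{3.6}
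$$

*Proof.* As a function of $(v,w)$, $G$ is homogeneous of degree $p+1$. Its derivatives are $G_w=f(u)-f(v)$ and $G_v=\Xi$. Therefore
$$
\int(G_w\Lambda w+\Xi\Lambda v)=\int(x\cdot\nabla G+nG)=0.
$$
Also $\int\Delta w\,\Lambda w=0$ and $w_t=\Delta w+G_w$. It follows that $\int w_t\Lambda w=-\int\Xi\Lambda v$. Differentiating $M$ gives
$$
M'=-\int|x|^2w_t^2-2\int w_t\Lambda w-\int|x|^2\Xi v_t,
$$
and (3.5) follows.

By (3.2), $|2\Lambda v-|x|^2v_t|\lesssim\tau^{-\beta}\langle x/\sqrt\tau\rangle^2$ on $[\tau,t]$. Moreover $|\Xi|\lesssim(|v|+|w|)^{p-\theta}|w|^\theta$. Write $\rho=\rho(t)$.

For $|x|>\rho$, (3.1) and (3.4) give
$$
\langle x/\sqrt\tau\rangle^2|\Xi|\lesssim|x|^{-Dp}(\rho/|x|)^{a\theta}.
$$
The integral of the right side is $O(\rho^D)$, because $n-Dp=D<a\theta$.

For $|x|\le\rho$, we have $|\Xi|\lesssim|u|^p+\rho^{-Dp}$. Cover $B_\rho\times[\tau,2\tau]$ by cylinders of radius $\rho/4$. Lemma 2.1(b) and Hölder's inequality bound the integral of $|\Xi|$ over this set by $C\tau\rho^D$. This proves (3.6). ∎

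## 4. Proof of the confinement theorem

### 4.1. The moment controls the core

The density of $M$ has no sign. We recover positivity by averaging in time.

**Lemma 4.1.** *If $\rho(t)$ is sufficiently large, then $\rho(t)^2\lesssim\sup_{2\le s\le t}M(s)$.*

*Proof.* After decreasing $t$, we may assume that $(x_*,t)\in\mathcal C$ and $|x_*|=\rho(t)=:\rho$. Below, $o(1)$ refers to $\rho\to\infty$. By (3.3), $t\to\infty$ and $\rho^2/t\to0$. A bar denotes the average over $I=[t-\rho^2,t]$. Lemma 2.1(a), applied to $u$ and $v$, gives
$$
\int_I\big(\|u_t\|_2^2+\|v_t\|_2^2\big)=o(1).\tag{4.1}
$$
Put $K=\int|x|^2|\nabla w|^2$. Hardy's inequality gives $\|w\|_2^2\le4n^{-2}K$.

**Step 1: $\overline K\gtrsim\rho^2$.** Since $\rho^D|u(x_*,t)|\ge\varepsilon$, Lemma 2.1(c) gives
$$
\rho^{-2}\iint_{Q_{\rho/4}(x_*,t)}\big(|\nabla u|^2+|u|^{p+1}\big)\ge c>0.
$$
Test the equation with $\psi^2u$, where $\psi=\chi(4(x-x_*)/\rho)$. At each time,
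$$
\int\psi^2\big(|\nabla u|^2+|u|^{p+1}\big)\lesssim\int_{B(x_*,\rho/2)}\Big(|\nabla u|^2+\frac{u^2}{\rho^2}+\rho^2u_t^2\Big)\lesssim\frac K{\rho^2}+\|v\|_{\dot H^1}^2+\rho^2\|u_t\|_2^2.
$$
The claim follows by averaging, using (3.1) and (4.1).

**Step 2: $\overline M\ge\frac1{4n}\overline K-o(\rho^2)$.** Fix a small $\eta=\eta(n)$. Choose a logarithmic cut-off $0\le\zeta\le1$ with $\zeta=1$ on $B_\rho$ and $|x||\nabla\zeta|+|x|^2|\nabla^2\zeta|\le\eta$. It can be supported in $B_{L\rho}$, where $L=L(\eta)$.

Testing $w_t=\Delta w+G_w$ with $|x|^2\zeta w$ gives
$$
M+\frac1{p+1}\int|x|^2\zeta ww_t=J_1+J_2,\tag{4.2}
$$
where
$$
J_1=\int|x|^2\Big(\frac\zeta n+\frac{1-\zeta}2\Big)|\nabla w|^2-D\int(1-\zeta)w^2+O(\eta)\|w\|_2^2,\qquad J_2=\int|x|^2\Big(\frac{\zeta wG_w}{p+1}-G\Big).
$$

Integrating $\operatorname{div}(x(1-\zeta)w^2)$ yields
$$
\int(1-\zeta)w^2\le\frac4{n^2}\int|x|^2(1-\zeta)|\nabla w|^2+\eta\|w\|_2^2.
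$$
Since $\frac12-\frac{4D}{n^2}\ge\frac14$, we obtain $J_1\ge K/(2n)$.

On $B_\rho$, Euler's identity shows that the integrand of $J_2$ equals $-|x|^2v\Xi/(p+1)$. By (3.1) and Lemma 2.1(b), its averaged integral is $O(\rho^{2+D}t^{-D/2})=o(\rho^2)$.

Outside $B_\rho$, the integrand is at most $C_n|x|^2(|w|^{p-1}+|v|^{p-1})w^2$ in absolute value. By (3.4), the first term contributes at most $C(n,a)\varepsilon^{p-1}K\le K/(4n)$. With $a'=\min(a,\frac32)$, the second contributes at most
$$
C\|v\|_\infty^{p-1}\rho^{2a'}t^{2-a'}.
$$
For $n\ge5$ this is $o(\rho^2)$, since $a'>1$ and $\|v\|_\infty^{p-1}\lesssim t^{-1}$. For $n\le4$ it is $O(1)$, since (3.2) gives $\|v\|_\infty^{p-1}\lesssim t^{-2}$.

Finally, Lemma 2.1(b) and (3.1) bound the average of $\|w\|_{L^2(B_{L\rho})}^2$ by $C\rho^2$. By (4.1), the integral on the left of (4.2) therefore has average $o(\rho^2)$. This proves Step 2 and the lemma. ∎

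### 4.2. Proof of Theorem 1.1

Put $y_j=\rho(2^j)^2\ge1$. Proposition 3.2 and Lemma 4.1 give
$$
y_J\le C+\sum_{j=1}^Jc_jy_j,\qquad c_j=C\,2^{j(1-\beta)}y_j^{D/2-1}.\tag{4.3}
$$
We claim that $\sum c_j<\infty$. For $n\le6$ this holds because $D/2\le1$ and $\beta>1$.

For $n\ge7$, we have $c_j=C(y_j/2^j)^{D/2-1}\to0$ by (3.3). The discrete Gronwall inequality then gives $y_J\lesssim2^{J/2}$. Hence $c_j$ decays geometrically, which proves the claim.

Choose $j_0$ with $\sum_{j>j_0}c_j\le\frac12$. Since $y_j$ is nondecreasing, (4.3) gives $y_J\le C'+\frac12y_J$. Thus $\rho$ is bounded.

**For (i).** The pointwise bound follows from (3.2) and (3.4). Lemma 3.1 also gives
$$
\int_{|x|>R}\big(|\nabla w|^2+|w|^{p+1}\big)\lesssim R^{-2a}
$$
for large $R$ and $t\ge2$. The sets $\{v(t):t\ge1\}$ and $\{u(t):t\le2\}$ are precompact in $\dot H^1$. This proves (1.2).

**For (ii).** Suppose that $\|u(t_k)\|_\infty\to0$ for some $t_k\to\infty$. By (1.2), $\|u(t_k)\|_{p+1}\to0$. The small-data theory gives $\|u(t)\|_\infty\to0$. Interior gradient estimates and (1.2) then give $u(t)\to0$ in $\dot H^1$. If there is no such sequence, the pointwise bound in (i) confines the maximum points.

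**For (iii).** Define $M_{x_0}$ as $M$ with $x$ replaced by $x-x_0$. Proposition 3.2 holds for it, with constants depending on $x_0$. Since $\rho$ is bounded, the source term in (3.5) is integrable on $[2,\infty)$. Hence $M_{x_0}(t)$ has a limit $M_\infty(x_0)\in[-\infty,\infty)$.

By Lemma 3.1, the density of $M_{x_0}$ is $O(|x|^{-2m})$ for large $|x|$, uniformly in $t\ge2$. This is integrable, because $a>1$ means $2m>n$. Together with Lemma 2.1(b), it shows that $\int_t^{t+1}|M_{x_0}|$ is bounded. So the limit is finite.

It remains to replace $w$ by $u$ on a fixed large ball $B_R$. The two densities differ by
$$
|x-x_0|^2\big(e(v)+\nabla v\cdot\nabla w-f(v)w\big)-D(v^2+2vw).
$$
The function $w(t)$ is bounded in $L^2(B_R)$ by Lemma 2.1(a),(b), and on $\partial B_R$ by (3.4). Also $v$, $\nabla v$ and $\Delta v$ tend to zero uniformly. After one integration by parts, the integral of the difference over $B_R$ tends to zero. ∎

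### 4.3. Proof of Corollary 1.2

In the frame of the $i$-th bubble, $u(t_k)$ converges weakly to $\iota_iW$. Suppose that $\lambda_{ik}$ or $z_{ik}$ is unbounded. Along a subsequence, the image of each $B_R$ in this frame either has measure tending to zero or leaves every compact set. Then
$$
\liminf_k\int_{|x|>R}|u(t_k)|^{p+1}\ge\int W^{p+1}
$$
for every $R$, contrary to (1.2).

Let $n\ge5$. Testing $\Delta W+W^p=0$ with $W$ and with $|x|^2W$ gives
$$
\int\big(|x|^2e(W)-DW^2\big)=\frac1n\int|x|^2|\nabla W|^2=\frac{n+2}{n-4}E(W).
$$
The last constant is a ratio of Beta integrals. By asymptotic orthogonality, the integral in Theorem 1.1(iii) splits into the contributions of the individual bubbles. Hence
$$
E(W)\sum_i\Big(|z_{ik}-x_0|^2+\frac{n+2}{n-4}\lambda_{ik}^2\Big)\to M_\infty(x_0)
$$
for every $x_0$. Comparing coefficients in $x_0$ finishes the proof. ∎

## 5. Approximate colliding solution and reduced equations

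From now on $n\ge7$, so $p<2$ and $D>2$. Constants depend only on $n$ and $N$. We work with functions invariant under the dihedral group of the polygon and under $O(n-2)$ acting on $(x_3,\dots,x_n)$.

### 5.1. Decomposition and coercivity

Consider parameters $\lambda_0\in[\frac12,2]$, $0<r\ll1$ and $\lambda\sim r^2$. In this section $o(1)$ refers to $r\to0$. Put $z_0=0$, and $\lambda_j=\lambda$, $z_j=re_j$ for $1\le j\le N$. For any profile $\psi$, write $\psi_j=\lambda_j^{-D}\psi((x-z_j)/\lambda_j)$. Set
$$
U=W_0-\sum_{j=1}^NW_j,\qquad\mathcal R=\Delta U+f(U),\qquad H=-\Delta-f'(U).
$$
For $u=U+\phi$, the equation reads
$$
u_t=\mathcal R-H\phi+\mathcal N,\qquad|\mathcal N|\lesssim\min\big(|\phi|^p,|U|^{p-2}\phi^2\big).\tag{5.1}
$$

The kernel of $\Delta+f'(W)$ in $\dot H^1$ is spanned by $Z^0=\Lambda W$ and $Z^k=\partial_kW$, $1\le k\le n$. This operator has exactly one positive eigenvalue $\nu$. Its eigenfunction $Y$ is radial and decays exponentially; see [Re, CMR]. We normalize $\|Y\|_2=1$.

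By the implicit function theorem, a symmetric function close to some $U$ in $\dot H^1$ has a locally unique decomposition $U+\phi$ with
$$
\langle\phi,(W^{p-1}Z^k)_j\rangle=0\qquad(0\le j\le N,\ 0\le k\le n).\tag{5.2}
$$
By symmetry, these are three conditions on the three parameters, namely those with $(j,k)=(0,0),(1,0),(1,1)$. We write
$$
\|\phi\|=\|\phi\|_{\dot H^1},\qquad X=\|\Delta\phi\|_2,\qquad a_j=\lambda_j^{-2}\langle\phi,Y_j\rangle\quad(j=0,1).
$$

**Lemma 5.1.** *If $r$ is small and $\phi$ is symmetric and satisfies (5.2), then*
$$
c\|\phi\|^2\le\langle H\phi,\phi\rangle+C(a_0^2+a_1^2).
$$
*If also $\phi\in\dot H^2$, then $X\lesssim\|H\phi\|_2$.*

*Proof.* We have $f'(U)-\sum_jf'(W_j)=o(1)$ in $L^{n/2}$.

Suppose the first estimate fails along a sequence with $r\to0$, $\|\phi\|=1$, $a_j\to0$ and $\limsup\langle H\phi,\phi\rangle\le0$. Let $\phi^{(j)}$ be the weak limit in the frame of $W_j$. Then
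$$
\sum_j\|\phi^{(j)}\|^2\le1,\qquad\int f'(U)\phi^2\to\sum_j\int f'(W)(\phi^{(j)})^2.
$$
Each $\phi^{(j)}$ is orthogonal to $Y$ and to all $W^{p-1}Z^k$. The quadratic form of $-\Delta-f'(W)$ is positive definite on such functions. Hence all $\phi^{(j)}$ vanish and $\langle H\phi,\phi\rangle\to1$, a contradiction.

For the second estimate, suppose $X=1$ and $\|H\phi\|_2\to0$, and use the $\dot H^2$ scaling. Each weak limit solves $-\Delta\phi^{(j)}=f'(W)\phi^{(j)}\in L^{2n/(n+2)}$. It therefore lies in $\dot H^1$, and it vanishes by (5.2). Local compactness gives $\|f'(U)\phi\|_2\to0$, which contradicts $X=1$. ∎

### 5.2. Interaction estimates

Put $\omega=\alpha_nD\int W^p$.

**Lemma 5.2.** *We have $\|\mathcal R\|_2^2\lesssim r^{n-1}$, $\|\mathcal R\|_{\dot H^{-1}}=o(1)$, $|\langle\mathcal R,Z^0_0\rangle|\lesssim r^{n-2}$, and*
$$
\begin{aligned}
\langle\mathcal R,Z^0_1\rangle&=\omega\lambda^D\big(S\lambda^Dr^{-2D}-\lambda_0^{-D}\big)+O(r^n|\ln r|),\\
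\langle\mathcal R,Z^1_1\rangle&=-\omega S\lambda^{2D+1}r^{-2D-1}+O(r^n|\ln r|).
\end{aligned}\tag{5.3}
$$
*Moreover,*
$$
|\langle\phi,HZ^k_j\rangle|\lesssim r^{n/2+1}X,\qquad|\langle\mathcal N,Z^k_j\rangle|\lesssim\lambda_j^2X^2+r^n.\tag{5.4}
$$

*Proof.* Let $g=(1+|x|/r)^{2-n}$ and $\Phi=U+W_1$. Let $\Omega_j=B(z_j,c_0r)$ for $j\ge1$, and $\Omega_0=\{|x|>r/c_0\}$. For small fixed $c_0$ and each $0\le j\le N$,
$$
\sum_{i\ne j}W_i\le\tfrac12W_j\ \text{ on }\Omega_j,\qquad W_j\lesssim g\ \text{ outside }\Omega_j.\tag{5.5}
$$
Also $|Z_j^k|\lesssim W_j$.

**The residual.** We have $\mathcal R=f(U)-f(W_0)+\sum_{j\ge1}f(W_j)$. Taylor's formula gives
$$
\mathcal R=f'(W_1)\Phi+O(1)\ \text{ on }\Omega_1,\qquad|\mathcal R|\lesssim\sum_{j\ge1}W_j^{p-1}\mathbf 1_{\Omega_j}+W_0^{p-1}g+g^p.
$$
Since $W_j^{p-1}\sim\lambda^2(\lambda+|x-z_j|)^{-4}$ for $j\ge1$, the first three bounds follow by integration.

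In $\langle\mathcal R,Z_1^k\rangle$, the $O(1)$ term and the complement of $\Omega_1$ contribute $O(r^n)$. On $\Omega_1$ we have $|\nabla^2\Phi|\lesssim r^{-2}$. Replacing $\Phi$ by its first-order Taylor polynomial at $z_1$ therefore costs
$$
Cr^{-2}\int_{\Omega_1}W_1^p|x-z_1|^2\lesssim r^n|\ln r|.
$$
Extending the resulting integral to $\mathbb R^n$ costs $O(r^n)$. Using $(e_1-e_j)\cdot e_1=\frac12|e_1-e_j|^2$, we compute
$$
\Phi(z_1)=\alpha_n\big(\lambda_0^{-D}-S\lambda^Dr^{-2D}\big)+O(r^2),\qquad\partial_1\Phi(z_1)=\alpha_nDS\lambda^Dr^{-2D-1}+O(r).
$$
Now (5.3) follows from parity and the identities
$$
\int f'(W)Z^0=-D\int W^p,\qquad\int x_1f'(W)Z^1=-\int W^p.
$$

**The linear term.** We have $HZ_j^k=(f'(W_j)-f'(U))Z_j^k$. By (5.5), this is $O(g\sum_{i=0}^NW_i^{p-1})$. For $i\ge1$,
$$
\|gW_i^{p-1}\|_{\frac{2n}{n+4}}\lesssim\lambda^2\big\|g|x-z_i|^{-4}\big\|_{\frac{2n}{n+4}}\lesssim r^{n/2+2}.
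$$
For $i=0$, since $n>6$,
$$
\|gW_0^{p-1}\|_{\frac{2n}{n+4}}\lesssim\|g\|_{\frac{2n}{n+2}}\lesssim r^{n/2+1}.
$$
The first bound in (5.4) follows from $\|\phi\|_{2n/(n-4)}\lesssim X$.

**The nonlinear term.** On $\Omega_j$ we have $|U|\sim W_j$. By (5.1) and Rellich's inequality, this region contributes at most $C\int W_j^{p-1}\phi^2\lesssim\lambda_j^2X^2$. For the complement we use Hölder's inequality and $p(n-4)>4$:
$$
\int g|\phi|^p\lesssim r^n\big(r^{2-n/2}X\big)^p\lesssim r^n+r^4X^2.
$$
This proves the second bound in (5.4). ∎

### 5.3. Reduced equations

Let $u=U+\phi$ be a solution with $\|\phi\|$ small, and put $d(t)=\|u_t\|_2$. Define corrected parameters by
$$
\tilde\lambda_0^{2-D}=\lambda_0^{2-D}+\frac{(D-2)\langle\phi,Z^0_0\rangle}{\lambda_0^D\|Z^0\|_2^2},\qquad\tilde\lambda^{2-D}=\lambda^{2-D}-\frac{(D-2)\langle\phi,Z^0_1\rangle}{\lambda^D\|Z^0\|_2^2},\qquad\tilde r=r+\frac{\langle\phi,Z^1_1\rangle}{\lambda\|Z^1\|_2^2}.
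$$
Since $Z^k\in L^{2n/(n+2)}$, we have $|\langle\phi,Z^k_j\rangle|\lesssim\lambda_j^2\|\phi\|$. So each corrected parameter equals the original one times $1+O(\|\phi\|)$. We measure the failure of balance by
$$
b=\ln\big(S^{1/D}\tilde\lambda\tilde\lambda_0/\tilde r^2\big).
$$

**Proposition 5.3.** *There is a positive function $\gamma\sim r^{n-6}$ such that*
$$
|\tilde\lambda_0'|\lesssim d^2+r^{n-2},\tag{5.6}
$$
$$
\frac{\tilde r'}{\tilde r}=-\frac\kappa S\lambda_0^{2-n}r^{n-4}\Big(e^{2Db}+O(\|\phi\|+r^{1/2})\Big)+O\big(r^{\frac{n-4}2}d+d^2\big),\tag{5.7}
$$
$$
b'=\gamma\big(e^{Db}-1+O(\|\phi\|+r)\big)+O\big(\gamma^{1/2}d+d^2\big),\tag{5.8}
$$
$$
\lambda_j^2a_j'=\nu a_j+O(\|\phi\|^p)+o(1)\qquad(j=0,1).\tag{5.9}
$$

*Proof.* **Step 1: rough bounds.** Sobolev's inequality gives $\|\mathcal N\|_2\lesssim\|\phi\|^{p-1}X$. By (5.1) and Lemmas 5.1 and 5.2,
$$
X\lesssim d+r^{(n-1)/2},\qquad\|u_t\|_{\dot H^{-1}}\lesssim\|\phi\|+o(1).\tag{5.10}
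$$
We have
$$
U_t=-\frac{\lambda_0'}{\lambda_0}Z^0_0+\frac1\lambda\sum_{j\ge1}\big(\lambda'Z^0_j+r'(e_j\cdot\nabla W)_j\big).
$$
Multiply (5.2) by $\lambda_j^{-2}$ and differentiate. This gives an almost diagonal system for $(\lambda_0'/\lambda_0,\lambda'/\lambda,r'/\lambda)$. The entries coupling the large bubble to the small ones are $O(\lambda^D)$. They remain small after multiplication by $\lambda^{-2}$, because $D>2$. Estimating the right side with $u_t$ in $L^2$, and then in $\dot H^{-1}$, gives
$$
|\lambda_0'|+|\lambda'|+|r'|\lesssim d,\qquad|\lambda_0'|+\lambda|\lambda'|+\lambda|r'|\lesssim\|\phi\|+o(1).\tag{5.11}
$$

Now differentiate $a_j$ and use (5.1). The linear term gives $\nu a_j+o(1)$, the residual gives $o(1)$, and the nonlinear term gives $O(\|\phi\|^p)$. By $\langle Y,Z^k\rangle=0$ and the second bound in (5.11), the parameter derivatives contribute $O(\|\phi\|^2)+o(1)$. This proves (5.9).

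**Step 2: projection onto the kernel.** Put
$$
\mathcal E=r^{n/2+1}d+r^4d^2+r^n|\ln r|.
$$
We have $\int W_1W_j\lesssim r^n$ for $j\ge2$, and $\int W_0W_1\lesssim r^{n-2}$. By (5.11), the other bubbles contribute $O(r^{n-2}d)$ to $\langle U_t,Z_1^k\rangle$, and $O(r^{n-4}d)$ to $\langle U_t,Z_0^0\rangle$. Pairing (5.1) with $Z_j^k$ and using (5.4) and (5.10) gives
$$
\begin{aligned}
\|Z^0\|_2^2\,\lambda\lambda'+\langle\phi_t,Z^0_1\rangle&=\langle\mathcal R,Z^0_1\rangle+O(\mathcal E),\\
\|Z^1\|_2^2\,\lambda r'+\langle\phi_t,Z^1_1\rangle&=\langle\mathcal R,Z^1_1\rangle+O(\mathcal E),\\
-\|Z^0\|_2^2\,\lambda_0\lambda_0'+\langle\phi_t,Z^0_0\rangle&=O(d^2+r^{n-2}).
\end{aligned}\tag{5.12}
$$

**Step 3: the corrections.** Differentiating the corrected parameters produces the left sides of (5.12). It also produces terms where $\partial_t$ falls on $\lambda_j^{-D}Z^0_j$ or $\lambda^{-1}Z^1_1$. These involve only the profiles
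$$
(\Lambda+D)Z^0,\qquad\nabla Z^0,\qquad(\Lambda+1)Z^1,\qquad\nabla Z^1.
$$
All of them are $O(\langle x\rangle^{1-n})$, because $\Lambda+D$ annihilates $|x|^{2-n}$. Since $n>6$, any such profile $\psi$ lies in $L^{2n/(n+4)}$, so $|\langle\phi,\psi_j\rangle|\lesssim\lambda_j^3X$. In the normalization of (5.12), the new terms are thus $O(\lambda_j^2dX)$. They are absorbed by the existing errors.

This proves (5.6). With (5.3), it also gives
$$
\frac{\tilde\lambda'}{\tilde\lambda}=\gamma\Big(S\Big(\frac{\lambda\lambda_0}{r^2}\Big)^D-1\Big)+O\Big(\frac{\mathcal E}{r^4}\Big),\qquad\tilde r'=-\kappa S\lambda^{2D}r^{-2D-1}+O\Big(\frac{\mathcal E}{r^2}\Big),
$$
where $\gamma=\omega\|Z^0\|_2^{-2}\tilde\lambda^{D-2}\lambda_0^{-D}$. Since $S(\lambda\lambda_0/r^2)^D=e^{Db}+O(\|\phi\|)$, equations (5.7) and (5.8) follow. ∎

## 6. Completion of the construction

*Proof of Theorem 1.3.* Fix a small $\delta>0$ and put $\eta=\sqrt\delta$. Then choose $r_0>0$ small depending on $\delta$.

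**Step 1: initial data.** For $s=(s_0,s_1,s_2)\in[-2,2]^3$, take
$$
\lambda_0(0)=1,\qquad r(0)=r_0,\qquad\lambda(0)=S^{-1/D}r_0^2e^{\eta s_2}.
$$
Let $\phi(0)$ be $\delta(s_0Y_0+s_1\sum_{j\ge1}Y_j)$ plus the combination of the $Z_j^k$ that enforces (5.2). Then $\|\phi(0)\|\lesssim\delta$. Since $\langle Y,Z^k\rangle=0$,
$$
\Big(\frac{a_0}\delta,\frac{a_1}\delta,\frac b\eta\Big)(0)=s+O(\eta).\tag{6.1}
$$

**Step 2: a priori bounds.** Let $C_*$ be a large constant independent of $\delta$. Suppose that, on an interval $[0,t]$,
$$
\|\phi\|\le C_*\delta,\quad\lambda_0\in[\tfrac12,2],\quad r\le2r_0,\quad|a_j|\le2\delta,\quad|b|\le2\eta.\tag{6.2}
$$
Then $\lambda\sim r^2$, and Section 5 applies. Expanding the energy gives
$$
E(u)=(N+1)E(W)+\tfrac12\langle H\phi,\phi\rangle+O(\|\phi\|^{p+1})+o(1),\tag{6.3}
$$
where $o(1)\to0$ as $r\to0$. The energy identity and Lemma 5.1 imply
$$
\|\phi\|\lesssim\delta,\qquad\int_0^td^2\lesssim\delta^2,\tag{6.4}
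$$
with constants independent of $C_*$.

By (5.7) and Young's inequality,
$$
-Cr^{n-4}-Cd^2\le(\ln\tilde r)'\le-cr^{n-4}+Cd^2.\tag{6.5}
$$
So $\hat r=\tilde r\exp(-C\int_0^td^2)$ equals $(1+O(\delta))r$ and satisfies $(\hat r^2)'\le-cr^{n-2}$. This gives $r\le\frac32r_0$ and $\int_0^tr^{n-2}\lesssim r_0^2$. By (5.6), $|\lambda_0-1|\lesssim\delta$. Thus the first three bounds in (6.2) are strictly improved.

By (6.5), $r$ and $\lambda$ stay bounded below on bounded time intervals. On such intervals $u(t)$ remains $O(\delta)$-close to a compact subset of $\dot H^1$, where the local existence time is uniform. Hence $u$ cannot blow up while (6.2) holds.

**Step 3: the topological argument.** By (5.9) and (6.4), $|a_j|$ is strictly increasing when $|a_j|\ge\delta/2$. By (5.8) and $\gamma^{1/2}d\le\eta^2\gamma+\eta^{-2}d^2$,
$$
|b|'\ge c\eta\gamma-C_1\eta^{-2}d^2\qquad\text{when }|b|\ge\eta/2.
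$$
Set
$$
I(t)=C_1\eta^{-2}\big(E(u(0))-E(u(t))\big)=O(\eta^2).
$$
Then $|b|+I$ is strictly increasing when $|b|\ge\eta/2$. Define
$$
P(t)=\Big(\frac{a_0}\delta,\ \frac{a_1}\delta,\ \frac b{\eta-I}\Big),
$$
and let $t_*(s)$ be the first time at which $|P(t)|_\infty\ge1$.

Suppose that $t_*(s)$ is finite for every $s$. By the strict monotonicity just shown, $P$ leaves the closed unit cube immediately after it touches the boundary. Continuous dependence on the data then shows that $t_*$ is continuous. So $s\mapsto P(t_*(s))$ is continuous and has no zero on $[-2,2]^3$. On the boundary of this cube $t_*=0$, and the map equals $s+O(\eta)$ by (6.1). This contradicts Brouwer's theorem.

Hence, for some $s$, the solution is global and satisfies (6.2) for all time.

**Step 4: convergence.** For this solution $\int_0^\infty(d^2+r^{n-2})<\infty$. Since $\hat r$ decreases, $r\to0$. By (5.10), $X(t_k)\to0$ along some sequence $t_k\to\infty$. We have $\|\nabla\phi\|_{L^2(B_R)}\lesssim RX$, and Theorem 1.1(i) controls $\phi$ outside $B_R$. Therefore $\|\phi(t_k)\|\to0$ and $E(u(t))\to(N+1)E(W)$. By (6.3) and Lemma 5.1,
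$$
\|\phi\|\lesssim|a_0|+|a_1|+o(1)\qquad(t\to\infty).
$$

Suppose that $A=\limsup_{t\to\infty}\max_j|a_j|$ is positive. Since $A\le\delta$, (5.9) gives $|a_j|'\ge cA$ at all late times when $|a_j|\ge A/2$. Then some $a_j$ is unbounded, which is false. Hence $A=0$ and $\|\phi(t)\|\to0$. By (5.6), $\lambda_0$ converges to some $\lambda_\infty>0$.

Since $r\to0$, (6.5) gives $\int_0^\infty r^{n-4}=\infty$, and so $\int_0^\infty\gamma=\infty$. For any $\eta'>0$, (5.8) gives
$$
|b|'\ge c\eta'\gamma-C_{\eta'}d^2
$$
at late times when $|b|\ge\eta'/2$. If $|b|\ge\eta'$ at a sufficiently late time, then $|b|$ becomes unbounded. Thus $b\to0$, that is, $\lambda=(1+o(1))S^{-1/D}r^2/\lambda_\infty$.

**Step 5: the rate.** Put $y=\tilde r^{4-n}$ and $c_*=(n-4)\kappa S^{-1}\lambda_\infty^{2-n}$. By (5.7),
$$
y'=c_*+o(1)+O\big(\sqrt y\,d+yd^2\big).
$$
For each $\eta'>0$, this gives $|y'-c_*|\le\eta'+C_{\eta'}yd^2$ at late times. Since $d^2$ is integrable, Gronwall's inequality yields $y/t\to c_*$. Rescaling the solution so that $\lambda_\infty=1$ completes the proof. ∎
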